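\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\def\cA{{\cal A}} \def\cE{{\cal E}} \def\cK{{\cal K}} \def\cL{{\cal L}}
\def\cN{{\cal N}} \def\cR{{\cal R}} \def\cV{{\cal V}} \def\cW{{\cal W}}
\def\BB{\mathbb{B}} \def\MM{\mathbb{M}} \def\PP{\mathbb{P}}
\def\RR{\mathbb{R}} \def\ZZ{\mathbb{Z}} \def\HH{\mathbb{H}} \def\CC{\mathbb{C}}
\def\sA{\mathsf{A}} \def\Tr{\mathrm{Tr}} \def\dG{\mathrm{d}\Gamma}
\def\qed{\hfill$\square$\medskip}

\title{The time of validity of the Hartree--Fock approximation\\ and the quantum Lenard--Balescu equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study an infinite $N$-component Fermi gas with mean field coupling $1/N$, at positive temperature in dimension $d\ge3$. For perturbations of the Gibbs state, the error of the time-dependent Hartree--Fock approximation is $O(\sqrt{t/N})$, and this order is optimal. At times $t=\tau N$, for every $\tau>0$, the covariance of the density fluctuations converges to the solution of the linearized quantum Lenard--Balescu equation, with its full dynamical screening. The corresponding test particle equation is derived as well. The pair potential is small but independent of $N$, and the interaction has an ultraviolet cutoff.
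\end{abstract}

\section{Introduction}

The time-dependent Hartree--Fock (TDHF) equation replaces the interaction between fermions by a self-consistent one-body field. It has no collision term, so it cannot describe relaxation to equilibrium. If each particle interacts with about $N$ others with strength $1/N$, collisions should become visible at times of order $N$. Lenard \cite{Len} and Balescu \cite{Bal} proposed a kinetic equation for that time scale; its quantum form appears in \cite{Bal2,WP}. Since the mean field is of order one, each collision polarizes the gas, and the cross section contains the frequency-dependent dielectric function of the medium.

We consider fermions with $N$ internal states, called flavors, and the Hamiltonian
\begin{equation}\label{H}
H=\sum_{\sigma=1}^N\dG_\sigma(\varepsilon)+\frac1{2N}\sum_{x,y}v(x-y):\!\rho_x\rho_y\!:\;-\;\bar\rho\,\hat v(0)\sum_x\rho_x .
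\end{equation}
Here $\rho_x$ is the total density at $x$, smeared by an ultraviolet cutoff $g$, and the last term is a neutralizing background. The volume is infinite and the density is of order $N$. For a homogeneous gas the quantum Lenard--Balescu equation reads
\begin{equation}\label{LB}
\begin{split}
\partial_\tau f_1=2\pi\int &(g_1g_2g_3g_4)^2\,\frac{|\hat v(k_3-k_1)|^2}{|\cE_f(k_3-k_1,\varepsilon_3-\varepsilon_1)|^2}\,\delta(\varepsilon_1+\varepsilon_2-\varepsilon_3-\varepsilon_4)\\
&\times\big[f_3f_4(1-f_1)(1-f_2)-f_1f_2(1-f_3)(1-f_4)\big]\,dk_2\,dk_3 .
\end{split}
\end{equation}
In it $\tau=t/N$ and $k_4=k_1+k_2-k_3$, the $\varepsilon_i$ are Hartree energies, and $\cE_f$ is the dielectric function of the distribution $f$.

We prove two results about the exact dynamics near its Gibbs state. Theorem~\ref{T1} bounds the error of the TDHF approximation by $C\sqrt{t/N}$. Theorem~\ref{T2} shows that at times $\tau N$ the fluctuations obey the linearization of (\ref{LB}), together with transport and the self-consistent force. There is no restriction on $\tau$. To our knowledge, no Lenard--Balescu equation, classical or quantum, has previously been derived from Hamiltonian dynamics on its own time scale.

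Bardos, Golse, Gottlieb and Mauser \cite{BGGM} justified the TDHF equation for bounded interactions in the mean field limit. They pointed out that their explic bound holds only for short times and that their method does not reach the thermodynamic limit. Later derivations, such as \cite{BPS} and, for extended gases, \cite{FPS}, also concern times far shorter than the collision time. The closest work on the Lenard--Balescu correction is by Duerinckx and Saint-Raymond \cite{DS}. They obtain it for classical particles near equilibrium at times $N^r$, $r<1/4$, when its effect is still vanishingly small. The relaxation time is reached in \cite{DL} for a toy model. Equilibrium correlations at kinetic times have been treated in regimes without screening: weakly nonlinear waves \cite{LS}, weakly coupled fermions \cite{LS2,MNST}, and dilute hard spheres \cite{BGSS}.

As in those last works, we use the stationarity of the Gibbs state to control remainders. We expand observables in Wick polynomials of the interacting state, a device developed for kinetic theory in \cite{LM,LP}. We treat particle-hole pairs as bosons, as in \cite{BNPSS}. Our dispersive estimates combine Kato smoothing \cite{Kato} with the linear response analysis of the Hartree equation, compare \cite{LeS}. The remainder estimate adapts a doubling argument from rough path theory \cite{Davie,BG}. With it, a second order expansion on short kinetic intervals suffices.

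The results have limitations. We derive the linearization of (\ref{LB}), and the nonlinear equation remains open. The potential must be small enough for the equilibrium cluster expansion to converge and for collective modes to be damped, although it does not tend to zero. We keep the ultraviolet cutoff. Finally, Planck's constant is fixed, so the classical problem of \cite{DS} is not covered.

Section~\ref{S2} introduces the Gibbs state and the limiting operators. Section~\ref{S3} represents the dynamics on a Fock space of pairs, and Section~\ref{S4} studies the resulting hierarchy. The theorems are stated and proved in Section~\ref{S5}. Three propositions are proved in the appendix.

\section{Definitions and notation}\label{S2}

Let $d\ge3$ and $\HH=\ell^2(\ZZ^d)$. Functions on the torus $[-\pi,\pi]^d$ are identified with Fourier multipliers on $\HH$. Every momentum integral includes the factor $(2\pi)^{-d}$. Let $\varepsilon$ and $g\not\equiv0$ be smooth, real and even, with
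\[
\varepsilon(k)=\tfrac12|k|^2\ \hbox{ on }\ \BB=\{|k|\le\tfrac12\},\qquad \mathrm{supp}\,g\subset\{|k|\le\tfrac14\}.
\]
The interacting modes thus have the continuum dispersion relation, and there are no umklapp processes. Fix $\beta>0$ and $\mu\in\RR$, and put
\[
n=\frac1{1+e^{\beta(\varepsilon-\mu)}},\qquad \bar\rho=\int g^2n\,dk,\qquad e_x=g|\delta_x\rangle\langle\delta_x|g .
\]
The one-particle space is $\HH\otimes\CC^N$. We write $\dG_\sigma(b)=\sum b(x,y)a^*_{x\sigma}a_{y\sigma}$ and $\rho_x=\sum_\sigma\dG_\sigma(e_x)$. The colons in (\ref{H}) denote normal ordering.

The potential $v$ is real, even and finitely supported. {\it Throughout, we assume $\|v\|_1\le v_0$, where $v_0>0$ is sufficiently small depending only on $d,\beta,\mu,\varepsilon,g$.} We set $\lambda=N^{-1/2}$ and $\langle y\rangle=1+|y|$. Constants $C$ do not depend on $N$, and $C_m$ denotes a constant bounded by $e^{Cm^2}$. The symbol $o(1)$ refers to $N\to\infty$.

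The TDHF equation for (\ref{H}) is $i\partial_tF=[h(F),F]$, where
\begin{equation}\label{HF}
\begin{split}
h(F)&=\varepsilon-\bar\rho\,\hat v(0)g^2+\Sigma(F),\\
\Sigma(F)&=\frac1N\sum_{x,y}v(x-y)\big(\Tr(e_yF)\,e_x-e_xFe_y\big).
\end{split}
\end{equation}

\subsection{Gibbs equilibrium states}

The kernels of $H$ are summable, so $\cK=i[H,\cdot\,]$ generates a group of automorphisms $\alpha_t$ of the CAR algebra. It is the limit of the dynamics in periodic boxes; see \cite[Section 6.2.1]{BR}.

Index the fields $a_\xi$ by $\xi=(x,\sigma,\pm)$, with $+$ for creation, and let $\bar\xi$ have the opposite sign. A family of kernels with $2m$ arguments is {\it regular} if, for $N\ge2m$, it has the form
\begin{equation}\label{reg}
N^{1-m}\sum_\pi\delta_\pi\,k^N_\pi .
\end{equation}
Here $\pi$ runs over the pairings of the $+$ arguments with the $-$ arguments, and $\delta_\pi$ forces paired flavors to agree. The functions $k_\pi^N$ do not depend on flavors and are translation invariant. They must be bounded by $C_m$, and converge as $N\to\infty$, in the $\ell^1$ norm over all positions but one.

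\begin{proposition}\label{P1}
The grand canonical Gibbs states of (\ref{H}) in periodic boxes converge to a state $\omega$ on $\ZZ^d$. Its truncated correlation functions are regular, and for $m=2$ the norms of the $k_\pi^N$ are $O(\|v\|_1)$. Its one-particle density is a multiplier $n_N$, and the kernel of $N(n_N-n)$ converges in $\ell^1$.
\end{proposition}

The appendix deduces this from a theorem of Salmhofer. The state $\omega$ is stationary and has the symmetries of $H$. Hence $\alpha_t$ is unitary for the inner product $\langle A,B\rangle_\omega=\omega(A^*B)$. Observables are regarded as vectors in the corresponding Hilbert space.

\subsection{Fluctuation fields and collision operators}

Let $\PP$ be the space of Hilbert--Schmidt operators on $\HH$ with $b=1_\BB b1_\BB$. Write $b(q,k)$ for the matrix element of $b$ from momentum $k-q/2$ to momentum $k+q/2$. The collective and the tagged fluctuation fields are
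\[
\Phi(b)=\lambda\sum_\sigma\big(\dG_\sigma(b)-\Tr(n_Nb)\big),\qquad
\Phi_*(b)=\sum_{x,y}b(x,y)\,a^*_{x1}a_{y2}.
\]
They extend from summable kernels to $\PP$ by Proposition~\ref{P2} below. By $U(N)$ symmetry, $\Phi_*(b)$ has the same time covariance as $2^{-1/2}(\dG_1(b)-\dG_2(b))$. It therefore describes a test particle. Define
\begin{gather*}
\gamma(q,k)=g(k+\tfrac q2)g(k-\tfrac q2),\qquad \Delta(q,k)=n(k-\tfrac q2)-n(k+\tfrac q2),\\
w(q,k)=n(k-\tfrac q2)\big(1-n(k+\tfrac q2)\big),\qquad (b,c)_0=\int\bar b\,c\,w\,dq\,dk .
\end{gather*}
The linearized Hartree generator on observables is $\cR=\cR_0+\cV$, where
\begin{equation}\label{R}
\cR_0b=iq\cdot k\,b,\qquad \cV b=i\hat v(q)\gamma(q,k)\int(\gamma\Delta b)(q,k')\,dk' .
\end{equation}
The Lindhard function and the dielectric function are
\[
\chi(q,t)=-i\int e^{itq\cdot k}\gamma^2\Delta\,dk,\qquad
\cE(q,E)=1+\hat v(q)\int_0^\infty e^{-iEt}\chi(q,t)\,dt .
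\]
The function $\chi$ is real, odd in $t$ and even in $q$. Since $\gamma^2\Delta/|q|$ is uniformly smooth in $k$, we have $|\chi|\le C(p)|q|\langle tq\rangle^{-p}$ for all $p$. In particular $|\cE|\ge1/2$.

For functions of $k\in\BB$ let $(\varphi,\psi)_0=\int\bar\varphi\psi\,n(1-n)\,dk$ and $\varphi_q(k)=\varphi(k-\frac q2)-\varphi(k+\frac q2)$. Introduce the collision measure
\[
d\nu=2\pi\,\frac{|\hat v(q)|^2\gamma(q,k)^2\gamma(q,k')^2}{|\cE(q,q\cdot k)|^2}\,\delta\big(q\cdot(k-k')\big)\,w(q,k)\,w(-q,k')\,dq\,dk\,dk' .
\]
The linearized and the test particle Lenard--Balescu operators are defined by
\begin{equation}\label{L}
(\varphi,\cL\varphi)_0=\frac14\int|\varphi_q(k)-\varphi_q(k')|^2d\nu,\qquad
(\varphi,\cL_*\varphi)_0=\frac12\int|\varphi_q(k)|^2d\nu .
\end{equation}
They are bounded, because integrating the delta function in one momentum costs $C/|q|$. Finally put
\[
\sA\varphi=\varphi+\beta\hat v(0)\,g^2\,(g^2,\varphi)_0 .
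\]
This positive invertible operator accounts for the variation of the Hartree energy. Indeed, if $f=n+n(1-n)\psi$, the linearization of (\ref{LB}) is $\partial_\tau\psi=-\cL\sA\psi$. The variation of $\cE_f$ drops out by detailed balance.

\section{Definition of the dynamics on a Fock space of pairs}\label{S3}

Let $\theta_\xi$ be Grassmann variables with left derivatives $\partial_\xi$. Let $\cW$ send a polynomial in the $\theta_\xi$ to the corresponding normally ordered polynomial in the $a_\xi$. By the definition of truncated correlations, $\omega(\cW\psi)=(e^{W(\partial)}\psi)(0)$, where $W$ is their even generating series. The Wick map of $\omega$ is
\[
\cA=\cW e^{-W(\partial)},\qquad\hbox{so that}\qquad\omega(\cA\psi)=\psi(0).
\]
Under $\cA$, left multiplication by $a_\xi$ becomes
\[
l_\xi=\theta_\xi+1_{\{\xi\ \mathrm{annihilates}\}}\partial_{\bar\xi}+[W(\partial),\theta_\xi],
\]
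and graded right multiplication becomes $l_\xi-\partial_{\bar\xi}$. Substitute these in $i[H,\cdot\,]$ and move the $\theta$'s to the left. This gives
\[
\cK\cA=\cA\sum_{j,m}G_{jm},
\]
where $G_{jm}$ has $j$ factors $\theta$ and $m$ factors $\partial$, with $j+m$ even. We have $G_{j0}=0$ because $\cK1=0$. We have $G_{0m}=0$ because $\omega\circ\cK=0$. Since $H$ is quartic, only $1\le j\le3$ occurs. The kinetic energy contributes only to $G_{11}$ and to the vanishing sum $\sum G_{0m}$.

The kernel of $G_{jm}$ is regular, if $\partial_\xi$ is counted as an argument $\bar\xi$. Indeed, it is a sum of connected contractions of a kernel of $H$ with at most four truncated correlations. Such contractions preserve the $\ell^1$ bounds. If $s$ kernels are joined by $t$ contractions, they form at most $t-s+1$ closed flavor loops, and this gives the power of $N$ in (\ref{reg}).

The terms $G_{11}$, $G_{31}$ and $G_{22}$ are determined by the action of $\cK$ on polynomials of degree at most two. They involve no correlation other than $n_N$. Thus $G_{11}$ is generated by $\varepsilon_N=h(n_N)$, and $G_{31}$ is the bare interaction vertex. On a quadratic observable with kernel $b$, the sum $G_{11}+G_{22}$ acts as
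\begin{equation}\label{lin}
b\longmapsto i[\varepsilon_N,b]+i\Sigma([b,n_N]).
\end{equation}
By (\ref{HF}) and Proposition~\ref{P1}, the kernel of $N(\varepsilon_N-\varepsilon)$ converges in $\ell^1$.

We now remove the flavor indices. Let $\MM_r$ be the $r$-th symmetric power of $\PP$, for $r\ge1$. Its factors are called {\it pairs}, and the two position variables of a pair are its {\it legs}. Put
\[
\theta(b)=\lambda\sum_{\sigma,x,y}b(x,y)\,\theta_{x\sigma+}\theta_{y\sigma-},\qquad
J(b_1\cdots b_r)=\cA\big(\theta(b_1)\cdots\theta(b_r)\big).
\]
Then $Jb=\Phi(b)$. We treat $\Phi_*$ at the same time. In that case the first pair is {\it tagged}: it is not symmetrized with the others, and $\theta(b_1)$ is replaced by $\sum b_1(x,y)\theta_{x1+}\theta_{y2-}$. The norm of an operator on $\MM_{\le r}=\MM_1\oplus\dots\oplus\MM_r$ is written $\|\cdot\|_r$. Bounds involving $C_r$ are asserted for large $N$ and $r\le\sqrt N$.

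An {\it elementary operator of type} $(j,m)$, with $j,m\ge1$, restricts $m$ legs to a common site and replaces them by $j$ new legs at that site. It may be preceded and followed by translations of individual legs, and it may regroup the legs into pairs. Type $(1,1)$ operators are just translations. In all other cases below, the new legs have momenta in $\mathrm{supp}\,g$. We therefore attach to each new leg a fixed smooth multiplier $\tilde g$, supported in $\BB$ and equal to $1$ on $\mathrm{supp}\,g$. Elementary operators on a given number of pairs are uniformly bounded.

A {\it local operator} is a linear combination of elementary operators whose coefficients converge in $\ell^1$ as $N\to\infty$. Connected contractions of local operators are local. For example, $\cV$ is local of type $(2,2)$.

Let $D^z_{ab}$ be the restriction of two legs $a,b$ to the relative position $z$. For the two legs of one pair this is, up to a phase,
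\[
D^z(q)b=\int b(q,k)e^{ik\cdot z}\,dk .
\]
An {\it absorption} is a local operator from two pairs to one, each term of which restricts both legs of an untagged pair, called the {\it target}, and at least one further leg. In Fourier variables each such term has the form
\begin{equation}\label{abs}
\int_{|q|\le1}Y(q)\otimes D^z(q)\,dq,\qquad \|Y(q)\|_{\PP\to\PP}\le C .
\end{equation}

\begin{proposition}\label{P2}
{\rm(a)} The limit $\langle b,c\rangle=\lim\langle\Phi(b),\Phi(c)\rangle_\omega$ equals $(b,(1+K)c)_0$, where $K$ is local of type $(2,2)$ with coefficients of $\ell^1$ norm $O(\|v\|_1)$. For the tagged pair the limit is $(b,c)_0$.

{\rm(b)} Give $\bigoplus\MM_r$ the Fock inner product built from these limits. Then $\|J\|_r\le C_r$, and $J^*J\to1$ in norm on each $\MM_{\le r}$.

{\rm(c)} On $\MM_1\times\MM_2$ the form $\lambda^{-1}\langle Jb,J\psi\rangle_\omega$ converges to a form $M(b,\psi)$. It is a summable combination of bounded forms in which some $D^z$ acts on an untagged pair of $\psi$.
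\end{proposition}

\noindent{\bf Proof.}
For Grassmann sources $\eta$ we have $\cA e^{\eta\cdot\theta}=e^{\eta\cdot a}/\omega(e^{\eta\cdot a})$. The expectation of a product of two such expressions is the exponential of the cumulants that involve both sources. So $\langle J\varphi,J\psi\rangle_\omega$ is a sum over partitions of the legs into blocks, each block meeting both $\varphi$ and $\psi$. A block carries a truncated correlation, whose spatial kernels are bounded operators between the two sides by Schur's test. There are at most $C_r$ terms.

Consider a connected component of such a diagram, with $p\ge2$ pairs, $s$ blocks and $c$ flavor loops. The blocks contain $p$ flavor lines in total. These lines are the edges of a connected incidence graph between blocks and loops, so $s+c\le p+1$. The weight of the component is therefore
\[
N^{s-p}N^{c}N^{-p/2}\le N^{1-p/2}.
\]
The two tagged pairs, if present, must lie on the same loop. The missing sum over that loop compensates their missing normalization, so the weight is the same.

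Only components with $p=2$ survive in the limit. They consist of two two-point blocks or, for untagged pairs, of one four-point block. This proves (a) and (b).

For (c), the leading diagrams have $p=3$ and $s+c=4$. Every block contains a leg of $b$, so $s\le2$. If $s=1$, every pair is alone on its loop. If $s=2$, some pair is alone on its loop, and it is not $b$, whose legs lie in different blocks. In both cases an untagged pair of $\psi$ has its two legs in one block.\qed

The norm in (a) is equivalent to the Hilbert--Schmidt norm. We use the same letter for an operator on a few pairs and for its second quantization, which costs a factor $Cr^C$ on $\MM_{\le r}$. Let $G_0$ act as $\cR$ on each untagged pair and as $\cR_0$ on the tagged pair. Let $G_f$ act as $\cR_0$ on every pair. Define the {\it emission} operator
\begin{equation}\label{emit}
B_+b=\sum_{x,y}v(x-y)\,i[e_x,b]\otimes e_y .
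\end{equation}
In the variables $(q,k)$ of the emitted pair, $B_+b=i[ge^{-iq\cdot x}g,b]\,\hat v(q)\gamma(q,k)$.

\begin{proposition}\label{P3}
The space $J\MM_{\le r}$ lies in the domain of $\cK$, and
\begin{equation}\label{hier}
\cK J=JG,\qquad G=G_0+\lambda(B_++B_-)+\lambda^2B' .
\end{equation}
Here $e^{tG_0}$ is unitary, $B_-$ is an absorption, and $B'$ does not raise the number of pairs. Up to an error of norm $\lambda C_r$, the operator $B'$ is a sum of local operators on at most six pairs. On $\MM_1$ it is local, and its fiber at $q=0$ vanishes.
\end{proposition}

\noindent{\bf Proof.}
Apply one term (\ref{reg}) of $G_{jm}$ to a product of pairs and sum over the flavors. The open flavor lines regroup the remaining legs into pairs, whose number changes by $(j-m)/2$. If $c\le m/2$ loops are closed, the result is a local operator times $N^{\kappa}$, where
\[
\kappa=1-\frac{j+m}2+c+\frac{j-m}4=1+c-\frac{j+3m}4 .
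\]
The triples $(j,m,c)$ with $\kappa\ge-1$ are
\[
\begin{array}{ll}
\kappa=0:&(1,1,0),\ (2,2,1);\\
\kappa=-\frac12:&(3,1,0),\ (1,3,1),\ (2,4,2);\\
\kappa=-1:&(2,2,0),\ (3,3,1),\ (1,5,2),\ (2,6,3).
\end{array}
\]
By (\ref{lin}) and Proposition~\ref{P1}, the first line gives $G_0$ plus $\lambda^2$ times a local operator. The term $(3,1,0)$ is $\lambda B_+$. In $(1,3,1)$ and $(2,4,2)$ each loop passes through a single untagged pair, so these terms are absorptions. All remaining terms go into $B'$. On $\MM_1$ the operator $G_0+\lambda^2B'$ is (\ref{lin}), which vanishes at $q=0$.

The identity (\ref{hier}) extends from summable kernels because $\cK$ is closed. Letting $N\to\infty$ in the antisymmetry of $\cK$ shows that $G_0$ is antisymmetric.\qed

The adjoint $B_+^\dagger$ is also an absorption. This follows from (\ref{emit}) and Proposition~\ref{P2}(a), since $(1+K)^{-1}$ is local by its Neumann series.

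\section{The pair hierarchy}\label{S4}

The next proposition, proved in the appendix, contains what we need about screening.

\begin{proposition}\label{P4}
The following bounds are uniform in $z$ and in the fiber $q\ne0$. They also hold for functions with values in a Hilbert space, and with $\cR_0$ in place of $\cR$:
\begin{gather}
\int_0^\infty|D^ze^{t\cR}f|^2dt\le\frac C{|q|}\|f\|^2,\qquad
\Big\|\int_0^\infty y(t)e^{t\cR}\gamma\,dt\Big\|^2\le\frac C{|q|}\int_0^\infty|y|^2dt,\label{kato}\\
\|D^z(e^{t\cR}-e^{t\cR_0})f\|_{L^2(0,T)}\le C\sum_{y\in\ZZ^d}\langle y\rangle^{-d-1}\|D^ye^{t\cR_0}f\|_{L^2(0,T)}.\label{comp}
\end{gather}
If $D^z$ acts on either of the two pairs produced by $B_+$, then in each fiber of the total momentum
\begin{equation}\label{decay}
\|D^ze^{tG_0}B_+b\|\le C\langle t\rangle^{-d/2}\|b\|,\qquad t\ge0 .
\end{equation}
\end{proposition}

Expanding $\gamma\Delta/|q|$ in a Fourier series in $k$, we also have
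\begin{equation}\label{Vfac}
\cV=|q|\,\gamma\sum_yc_y(q)D^y(q),\qquad |c_y(q)|\le C\langle y\rangle^{-d-1}.
\end{equation}
Put $B=B_++B_-$. The second order expansion of the hierarchy (\ref{hier}) is $S(t)=e^{tG_0}+S_1(t)+S_2(t)$, where
\begin{align*}
S_1(t)&=\lambda\int_0^te^{(t-u)G_0}Be^{uG_0}\,du,\\
S_2(t)&=\int_0^te^{(t-u)G_0}\big(\lambda BS_1(u)+\lambda^2B'e^{uG_0}\big)\,du .
\end{align*}

\begin{lemma}\label{L1}
For $t=hN$ with $0\le h\le1$,
\[
\|S_1(t)\|_r\le Cr^C\sqrt h,\qquad\|S_2(t)\|_r\le(Cr^C+\lambda C_r)\,h .
\]
\end{lemma}

\noindent{\bf Proof.}
Apply the second bound in (\ref{kato}) to the emitted pair and integrate over $|q|\le1$. For any function $\psi(u)$ with values in $\MM_{\le r}$, this gives
\begin{equation}\label{em}
\Big\|\int_0^te^{(t-u)G_0}B_+\psi(u)\,du\Big\|^2\le Cr^C\int_0^t\|\psi(u)\|^2du .
\end{equation}
For a term (\ref{abs}), put $a(u)=\int\|D^z(q)e^{u\cR}\psi\|\,dq$, the operators acting on the target. The Cauchy--Schwarz inequality and (\ref{kato}) give
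\begin{equation}\label{ab}
\int_0^ta(u)^2du\le C\int_0^t\big\||q|^{1/2}D^ze^{u\cR}\psi\big\|^2du\le C\|\psi\|^2 .
\end{equation}
These two bounds control $S_1$. Combined with the bound on $S_1$, they control the terms of $S_2$ in which the later operator is $B_+$ or the earlier one is $B_-$. The term with $B'$ is bounded directly.

It remains to treat an emission followed by an absorption. Suppose first that the target took no part in the emission. Then $D^z(q)$ commutes with the emission, and the term is at most
\begin{equation}\label{old}
Cr^C\lambda\int_0^t\sqrt h\,a(u)\,du\le Cr^Ch\,\|a\|_{L^2(0,t)} .
\end{equation}
Otherwise the target is {\it fresh}, meaning that it is one of the two pairs produced by the emission. Then (\ref{decay}) is integrable in the time between the two events, and the term is at most $Cr^C\lambda^2t\|\psi\|$.\qed

By (\ref{decay}), the terms with a fresh target equal
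\begin{equation}\label{Z}
\begin{gathered}
\lambda^2\int_0^te^{(t-u)G_0}Ze^{uG_0}du+o(1),\\
Z=\int_0^\infty e^{-sG_0}\big[B_-e^{sG_0}B_+\big]_{\rm fresh}\,ds .
\end{gathered}
\end{equation}

We show next that pairs which are not reabsorbed at once never interact again. A bounded family $\psi=(\psi_N)$ in $\MM_r$, $r\ge2$, is called {\it separated} if, for every $\tau$ and $z$,
\begin{align}
\int_0^{\tau N}\big\||q|^{1/2}D^ze^{tG_f}\psi\big\|^2dt&\to0\quad\hbox{for every pair},\label{sep1}\\
\frac1N\int_0^{\tau N}\big\|D^z_{ab}e^{tG_f}\psi\big\|^2dt&\to0\quad\hbox{for all legs }a\ne b.\label{sep2}
\end{align}
For fixed $r$ and $\tau$, both expressions are at most $C\|\psi\|^2$, uniformly in $z$. So the separated families form a vector space which is closed for the seminorm $\limsup_N\|\cdot\|$. It is invariant under translations of legs, and under $e^{tG_f}$ for $0\le t=O(N)$.

\begin{lemma}\label{L2}
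Fix $h\in(0,1]$ and put $T=hN$. Let $\psi$ be a bounded family in $\MM_r$, separated if $r\ge2$. Let $S^+$ and $S^{++}$ be the terms of $S_1(T)$ and $S_2(T)$ that contain only emissions. Then
\[
S(T)\psi=S^0\psi+S^+\psi+S^{++}\psi+o(1),\qquad S^0\psi\in\MM_r,
\]
with the following properties.

{\rm(a)} If $r\ge2$, then $S^0\psi=e^{TG_0}\psi'$, where $\psi'$ and $S^0\psi$ are separated. If $r=1$, then
\[
S^0=e^{TG_0}+\lambda^2\int_0^Te^{(T-u)G_0}(Z+B')e^{uG_0}du .
\]

{\rm(b)} $\|S^+\psi\|^2\le Crh\|\psi\|^2+o(1)$, with $C$ independent of $r$ and $h$.

{\rm(c)} $S^+\psi$ and $S^{++}\psi$ are separated. They are asymptotically orthogonal to $e^{TG_0}\psi'$ for every separated $\psi'$.
\end{lemma}

\noindent{\bf Proof.}
{\it Consequences of separation.} Let $\psi$ be separated. Duhamel's formula, (\ref{Vfac}), the second bound in (\ref{kato}), and (\ref{sep1}) show that on any pair
\begin{equation}\label{free}
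\sup_{0\le t\le\tau N}\|(e^{t\cR}-e^{t\cR_0})\psi\|\to0 .
\end{equation}
Thus $G_0$ may be replaced by $G_f$ on any set of pairs of $\psi$, and $e^{tG_0}\psi$ is separated. By (\ref{comp}) and (\ref{sep1}), the middle expression in (\ref{ab}) tends to zero. Hence
\begin{equation}\label{noabs}
\|a\|_{L^2(0,T)}\to0,\qquad\int_0^T\|B_-e^{uG_0}\psi\|^2du\to0 ,
\end{equation}
and the same holds for $B_+^\dagger$. Finally, an elementary operator $E$ of type $(j,m)$ with $m\ge2$ factors through some $D^z_{ab}$. So (\ref{sep2}) and (\ref{free}) give
\begin{equation}\label{nomeet}
\lambda^2\int_0^T\|Ee^{uG_0}\psi\|\,du\to0 .
\end{equation}

{\it Proof of} (a). For $r=1$ there is nothing to absorb before an emission, and the formula is (\ref{Z}). Let $r\ge2$. By (\ref{noabs}) and (\ref{old}), all absorptions of targets that are not fresh are negligible. This leaves the terms with $Z$ and $B'$.

Cut the integral defining $Z$ at $s=L$, with an error $O(L^{-1/2})$. Expand the propagators of the participating pairs in their convergent Dyson series in $\cV$. For bounded times the free propagators are summable combinations of translations. The emission and the absorption are linked through the fresh target, and every participating pair has a leg attached to one of them. Each diagram is therefore connected, and the truncated operator is local.

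By (\ref{nomeet}), only the terms of type $(1,1)$ in $Z$ and $B'$ survive. These are combinations of translations of legs, which commute with $G_f$ and preserve separation. Using (\ref{free}) and letting $L\to\infty$ proves (a).

{\it Proof of} (b). For $r=1$ use (\ref{em}). For $r\ge2$, unitarity gives $\|S^+\psi\|^2=2\,\mathrm{Re}\,\langle e^{TG_0}\psi,\tilde S\psi\rangle$, where $\tilde S$ is the second order term in which $B_+$ is followed by the absorption $B_+^\dagger$. The argument just given applies to $\tilde S$. Targets that are not fresh are negligible. So are the terms involving two of the original pairs, by (\ref{nomeet}). What remains is a sum of $r$ one-pair operators, each of norm at most $Ch$ by (\ref{decay}).

{\it Proof of} (c). Both vectors have the form
\[
\zeta=\lambda\int_0^Te^{(T-u)G_0}B_+\psi(u)\,du
\]
with $\psi(u)$ uniformly bounded. The orthogonality follows from (\ref{noabs}) for $B_+^\dagger$ and $\psi'$. We claim that $\zeta$ is separated if, for each fixed $u/N$, the family $\psi(u)$ is separated or lies in $\MM_1$. Applying the claim twice proves (c).

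On the pairs not involved in the emission we may replace $G_0$ by $G_f$, by (\ref{free}), (\ref{em}) and dominated convergence. On the two pairs produced, put $E_L=e^{-LG_f}e^{LG_0}B_+$. For $t\ge L$,
\[
e^{tG_0}B_+-e^{tG_f}E_L=\int_L^te^{(t-s)G_f}(G_0-G_f)e^{sG_0}B_+\,ds .
\]
Insert this in $\zeta$ and use (\ref{Vfac}). Apply the second bound in (\ref{kato}), for $\cR_0$, in the variable $u+s$, and apply (\ref{decay}) in the variable $s$. The right side then contributes $O(\lambda\sqrt T\,L^{-1/2})$. The times $u>T-L$ contribute $o(1)$.

As in (a), the operator $E_L$ is local. Its terms have type $(3,1)$ or $(4,2)$. So it suffices to treat
\[
\zeta'=\lambda\int_0^Te^{(T-u)G_f}E\,\psi(u)\,du
\]
for an elementary $E$ with at least three new legs, and to bound $\zeta'$ uniformly in $E$.

The kernel $U_t(x)$ of $e^{it\varepsilon}\tilde g$ satisfies $\|U_t\|_\infty\le C\langle t\rangle^{-d/2}$ and $\|U_t\|_2\le C$. Let $a$ be a new leg and $b$ any other leg. There is a new leg different from both. Once its bounded propagator is removed, its position records the site $y$ of the creation. Different $y$ therefore give orthogonal vectors. The leg $a$ contributes a factor $|U_t(x-y)|$, up to a translation, and the sum over $x$ is controlled by the $\ell^2$ norm in the leg $b$. Hence
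\begin{equation}\label{new}
\|D^z_{ab}e^{tG_f}E\|\le C\langle t\rangle^{-d/2}.
\end{equation}
It follows that $\|D_{ab}^ze^{tG_f}\zeta'\|\le C\lambda\langle t\rangle^{-1/2}$. The square of this has integral $O(N^{-1}\log N)$ over $[0,\tau N]$. This gives (\ref{sep1}) and (\ref{sep2}) whenever a new leg is involved.

The proof of (\ref{new}) also gives $\|E^*e^{tG_f}E\|\le C\langle t\rangle^{-d/2}$ in the $\ell^2$ norm. So (\ref{em}) holds for $E$ and $G_f$, and $\zeta'$ is uniformly bounded. If neither $a$ nor $b$ is new, then $D_{ab}^z$ commutes with $E$ up to a change of $z$. The same bound yields
\[
\|D^z_{ab}e^{tG_f}\zeta'\|^2\le\frac CN\int_0^T\|D^{z'}_{ab}e^{(t+T-u)G_f}\psi(u)\|^2du ,
\]
and likewise with the weight $|q|^{1/2}$ for a pair. This case cannot occur when $\psi(u)\in\MM_1$. Otherwise the separation of $\psi(u)$ and dominated convergence finish the proof.\qed

\section{Accuracy of the TDHF approximation and the kinetic limit}\label{S5}

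The two theorems are stated first, and their proofs follow a short discussion.

\begin{theorem}\label{T1}
For all sufficiently large $N$, all $t\ge0$ and all $b\in\PP$,
\begin{equation}\label{acc}
\|\alpha_t\Phi(b)-\Phi(e^{t\cR}b)\|_\omega\le C\sqrt{t/N}\,\|b\|_{\rm HS}.
\end{equation}
Let $\omega'$ be a $U(N)$-invariant state with $|\omega'(A)|\le\Lambda\|A\|_\omega$ for all $A$. Let $\cN_1(t)$ be the one-particle density of $\omega'\circ\alpha_t$, and let $F(t)$ solve the TDHF equation with $F(0)=\cN_1(0)$. There are $c,C>0$, depending on $\Lambda$ but not on $N$, such that on $\HH\otimes\CC^N$
\begin{equation}\label{acc2}
\big\|1_\BB\big(\cN_1(t)-F(t)\big)1_\BB\big\|_{\rm HS}\le C\sqrt{t/N}\qquad\hbox{for }0\le t\le cN .
\end{equation}
\end{theorem}

A {\it test function} is a function $\varphi(X,k)$ whose Fourier transform $\hat\varphi(p,k)$ in $X\in\RR^d$ is smooth and compactly supported in $\RR^d\times\{|k|<1/2\}$. Its quantization on the length scale $\ell$ is
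\[
b_\varphi(x,y)=\ell^{-d/2}\int\varphi\Big(\frac{x+y}{2\ell},k\Big)e^{ik\cdot(x-y)}dk ,
\]
that is, $b_\varphi(q,k)=\ell^{d/2}\hat\varphi(\ell q,k)$. So $\Phi(b_\varphi)$ is the normalized fluctuation of the Wigner function, tested against $\varphi$.

\begin{theorem}\label{T2}
Let $\ell=\ell_N$ satisfy $N/\ell\to c\in[0,\infty)$. For every $\tau\ge0$ and all test functions $\varphi,\psi$,
\begin{align*}
\lim_{N\to\infty}\omega\big(\Phi(b_\psi)^*\,\alpha_{\tau N}\Phi(b_\varphi)\big)
&=\int\big(\psi,\ \sA^{-1}e^{\tau\sA(c\,k\cdot\nabla_X-\cL)}\varphi\big)_0\,dX,\\
\lim_{N\to\infty}\omega\big(\Phi_*(b_\psi)^*\,\alpha_{\tau N}\Phi_*(b_\varphi)\big)
&=\int\big(\psi,\ e^{\tau(c\,k\cdot\nabla_X-\cL_*)}\varphi\big)_0\,dX .
\end{align*}
\end{theorem}

For $c=1$ these are the spatially inhomogeneous linearized and test particle Lenard--Balescu equations, written for observables. The case $c=0$ is the homogeneous one. There $e^{\tau N\cR}b_\varphi-b_\varphi\to0$, so the mean field approximation predicts no change. Theorem~\ref{T2} gives instead
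\[
\lim_{N\to\infty}\|\alpha_{\tau N}\Phi(b_\varphi)-\Phi(e^{\tau N\cR}b_\varphi)\|_\omega^2=2\tau\int(\varphi,\cL\varphi)_0\,dX+O(\tau^2).
\]
If $v\ne0$ then $\cL\ne0$, as one sees by inserting a product of two different components of $k$ in (\ref{L}). Hence the order in (\ref{acc}) is optimal.

Both theorems rest on the following bound for the remainder $R(t)=\alpha_tJ-JS(t)$.

\begin{lemma}\label{L3}
Let $\varrho_r=\sup_{0<h\le1}h^{-3/2}\|R(hN)\|_r$. Then $\limsup_{N\to\infty}\varrho_r\le Cr^C$.
\end{lemma}

\noindent{\bf Proof.}
By (\ref{hier}),
\[
R(t)=\int_0^t\alpha_{t-s}J\big(\lambda BS_2+\lambda^2B'(S_1+S_2)\big)(s)\,ds .
\]
Lemma~\ref{L1} therefore gives the crude bound $\varrho_r\le C_r\sqrt N$.

Let $u_r\ge1$ be the least common bound for $J$, $h^{-1/2}S_1(hN)$ and $h^{-1}S_2(hN)$ on $\MM_{\le r+4}$, over $0<h\le1$. Then $u_r\le C_r$ and $\limsup_Nu_r\le Cr^C$. We have the exact identities
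\begin{gather*}
R(2t)=\alpha_tR(t)+R(t)S(t)+J\big(S(t)^2-S(2t)\big),\\
S(t)^2-S(2t)=(S_1S_2+S_2S_1+S_2^2)(t).
\end{gather*}
Both $\alpha_t$ and $e^{tG_0}$ are unitary. So, for $t=hN$ and $h\le1/2$,
\[
\|R(2t)\|_r\le2\|R(t)\|_r+2u_r\sqrt h\,\|R(t)\|_{r+2}+3u_r^3h^{3/2}.
\]
Unitarity also gives $\|R(t)\|_{r+2}\le4u_r^2$. Interpolating this with the definition of $\varrho_{r+2}$,
\[
\|R(t)\|_{r+2}\le(4u_r^2)^{1/3}\varrho_{r+2}^{2/3}\,h .
\]
Divide by $(2h)^{3/2}$ and take the supremum. Since $2<2^{3/2}$ and $\varrho_r$ is finite, the first term can be absorbed, and
\[
1+\varrho_r\le Cu_r^3(1+\varrho_{r+2})^{2/3}.
\]
Iterating $m=\lfloor\log N\rfloor$ times, we obtain
\[
\log(1+\varrho_r)\le\sum_{i<m}(2/3)^i\log(Cu_{r+2i}^3)+(2/3)^m\log\big(1+C_{r+2m}\sqrt N\big).
\]
The last term tends to zero. The summands are dominated by $C(2/3)^i(r+2i)^2$. The upper limit is therefore at most $C\sum_i(2/3)^i\log(1+r+2i)\le C\log(1+r)$.\qed

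\noindent{\bf Proof of Theorem~\ref{T1}.}
For $t\le N$, (\ref{acc}) follows from Lemmas~\ref{L1} and \ref{L3} with $r=1$. For $t\ge N$ it follows from unitarity.

Write $\sqrt N\,1_\BB(\cN_1(t)-n_N)1_\BB=\tilde u(t)\otimes1$, and define $u(t)$ in the same way from $F(t)$. The left side of (\ref{acc2}) is $\|\tilde u-u\|_{\rm HS}$. We have $\Tr(b\tilde u(t))=\omega'(\alpha_t\Phi(b))$, so $\|u(0)\|\le C\Lambda$. Let $P_t$ be the transpose of $e^{t\cR}$ for the trace pairing. Then (\ref{acc}) gives $\|\tilde u(t)-P_tu(0)\|\le C\Lambda\sqrt{t/N}$.

The operator $h(F)$ commutes with $1_\BB$ and depends only on $1_\BB F1_\BB$. By (\ref{HF}) and Proposition~\ref{P1}, $u(t)=P_tu(0)+\int_0^tP_{t-s}f(s)\,ds$, where
\[
\|f\|\le C\lambda\,a\,\|u\|+C\lambda^2(\|u\|+\|u\|^2),\qquad a=\int\Big|\int\gamma u\,dk\Big|\,dq .
\]
For the linear flow, the dual of the second bound in (\ref{kato}) controls $\|a\|_{L^2}$, as in (\ref{ab}). Hence $Y=\sup_{[0,t]}\|u\|+\|a\|_{L^2(0,t)}$ satisfies
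\[
Y\le C\Lambda+C\sqrt{t/N}\,(Y+Y^2)\qquad\hbox{for }t\le N.
\]
By continuity, $Y$ stays bounded for $t\le cN$. Then $\|u(t)-P_tu(0)\|\le C\sqrt{t/N}$, which proves (\ref{acc2}).\qed

Local operators commute with translations, and their fibers depend strongly continuously on the total momentum. By (\ref{decay}), the same holds for $Z$ on $\MM_1$. This operator converges in norm as $N\to\infty$. Let $Z_0$ be the fiber of its limit at momentum zero. It is computed in the appendix.

\begin{proposition}\label{P5}
In the zero fiber, $\langle\varphi,\psi\rangle=(\varphi,\sA^{-1}\psi)_0$ and $Z_0=-\sA\cL$. For the tagged pair, $Z_0=-\cL_*$.
\end{proposition}

\noindent{\bf Proof of Theorem~\ref{T2}.}
We may assume $\tau>0$. Take $h=\tau/m$ small, $T=hN$ and $r_0=\lfloor h^{-\kappa}\rfloor$. Here $\kappa>0$ is so small that $r_0^Ch^{1/2}\to0$ as $h\to0$, for each of the finitely many exponents $C$ below. We let $N\to\infty$ first and $m\to\infty$ afterwards. Let $\Pi$ project onto $\MM_{\le r_0}$, and set
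\[
\zeta_0=b_\varphi,\qquad\zeta_j=\Pi S(T)\zeta_{j-1}.
\]
By Lemma~\ref{L2} and induction, the components of $\zeta_j$ with at least two pairs are separated. The one-pair component is $(S^0)^jb_\varphi+o(1)$.

{\it The number of pairs.} Let $\zeta^r$ be the $r$-pair component of $\zeta_{j-1}$. Lemma~\ref{L3}, Proposition~\ref{P2}(b) and the unitarity of $\alpha_T$ imply
\[
\|S^0\zeta^r\|^2+\|S^+\zeta^r\|^2+\|S^{++}\zeta^r\|^2\le(1+Cr_0^Ch^{3/2})\|\zeta^r\|^2+o(1).
\]
Fix $p\ge1$ and give the component in $\MM_r$ the weight $r^{2p}$. Raising $r$ by one increases the weight by at most $C(p)r^{2p-1}$. By Lemma~\ref{L2}(b), this costs at most $C(p)h\,r^{2p}\|\zeta^r\|^2+o(1)$. By Lemma~\ref{L1}, the relative cost of $S^{++}$ is at most $C(p)r_0^Ch^2$.

Among the cross terms between different $r$, those containing $S^0$ tend to zero by Lemma~\ref{L2}(a,c). The others satisfy
\[
|\langle S^+\zeta^{r+1},S^{++}\zeta^r\rangle|\le Cr_0^Ch^{3/2}\|\zeta^{r+1}\|\,\|\zeta^r\| .
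\]
So each step multiplies the upper limit of the weighted sum by at most $1+C(p)h$. Consequently
\begin{equation}\label{mom}
\limsup_{N\to\infty}\sum_rr^{2p}\|\zeta_j^r\|^2\le C(p,\tau,\varphi),\qquad0\le j\le m .
\end{equation}

{\it The total error.} We have
\[
\alpha_TJ\zeta_{j-1}-J\zeta_j=R(T)\zeta_{j-1}+J(1-\Pi)S(T)\zeta_{j-1}.
\]
The last term involves only the components of $\zeta_{j-1}$ with $r\ge r_0-1$. Summing over $j$, and using unitarity, Lemma~\ref{L3} and (\ref{mom}), we find
\[
\limsup_{N\to\infty}\|\alpha_{\tau N}Jb_\varphi-J\zeta_m\|_\omega\le C(p,\tau,\varphi)\big(r_0^Ch^{1/2}+h^{-1}r_0^{C-p}\big).
\]
For $p$ large, the right side tends to zero with $h$. Also, by Proposition~\ref{P2}(b),
\[
\langle Jb_\psi,J\zeta_m\rangle_\omega=\langle b_\psi,(S^0)^mb_\varphi\rangle+o(1).
\]

{\it The one-pair component.} Rescale $q=q'/\ell$, with $q'$ in a fixed compact set. Since $\Delta=\beta\,q\cdot k\,n(1-n)+O(|q|^2)$, formula (\ref{R}) shows that $N\cR$ converges to $V=ic\,\sA\,q'\cdot k$. The fibers of $Z+B'$ converge strongly to $Z_0$, by Proposition~\ref{P3}. Therefore $S^0$ converges strongly to
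\[
e^{hV}+\int_0^he^{(h-s)V}Z_0e^{sV}ds=e^{h(V+Z_0)}+O(h^2).
\]
The $m$-th power of this operator tends to $e^{\tau(V+Z_0)}$ as $m\to\infty$. Proposition~\ref{P5} now gives the first limit. For the tagged pair $V=ic\,q'\cdot k$, which gives the second.\qed

\section{Appendix: the proofs of Propositions~\ref{P1}, \ref{P4} and \ref{P5}}

\subsection{Proof of Proposition~\ref{P1}}

We use the following result of Salmhofer \cite[Theorem 1 and Section 3]{Sal}. Let $|\cdot|_{1,\infty}$ denote the supremum over one argument of the sum over all the others. Consider a free Fermi system on a finite set, whose imaginary time covariance has determinant bound $\delta$ and decay constant $\alpha$. Add a normally ordered interaction with kernels $V_m$, and put $\|V\|=\sum_m(3\delta)^{2m}|V_m|_{1,\infty}$. Suppose that $\vartheta=2\alpha\delta^{-2}\|V\|\le1/2$. Then the truncated $2m$-point function is the sum of its perturbation series, and the term of order $p\ge1$ has $|\cdot|_{1,\infty}$ norm at most
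\begin{equation}\label{sal}
3\,(m!)^2(\alpha/\delta)^{2m}\,\vartheta^{p-1}\|V\| .
\end{equation}

In our case the covariance is diagonal in flavor and $\varepsilon$ is smooth. So $\alpha$ and $\delta$ are bounded independently of $N$ and of the box \cite{PS}. The sum over the second flavor in (\ref{H}) cancels the factor $1/N$. We may therefore take $\vartheta=C\|v\|_1$ for every $N\ge1$. Each order is a finite sum of connected Feynman graphs with summable kernels, and converges as the box grows. Hence the states converge, and (\ref{sal}) persists.

Following the open flavor lines of the graphs gives the form (\ref{reg}). The function $N^{1-m}k_\pi^N$ is read off by giving distinct flavors to the $m$ lines. With one flavor fixed, there are $(N-1)\cdots(N-m+1)\ge(N/2)^{m-1}$ ways of doing so. So each order of $k_\pi^N$ is bounded by $2^m$ times (\ref{sal}). Each order is also a Laurent polynomial in $N$ with coefficients in $\ell^1$. Being bounded, it converges. Summing over $p$ proves regularity and the bound for $m=2$.

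The term of order $p$ in $n_N$ is a polynomial $P_p(1/N)$ of degree at most $p$. Its constant term comes from the graphs in which the interaction lines join the fermion loops and the open line in a tree. These graphs are the expansion of the Hartree equation
\[
f=\big(1+e^{\beta(\varepsilon+\hat v(0)g^2(\int g^2f-\bar\rho)-\mu)}\big)^{-1},
\]
whose unique formal solution is $f=n$. So $P_p(0)=0$ for $p\ge1$.

Thus $N^pP_p(1/N)$ is a polynomial in $N$ of degree less than $p$. Its norm at $N=1,\dots,p$ is at most $C\vartheta^pp^p$. For $N>p$, Lagrange interpolation gives
\[
\|NP_p(1/N)\|_{\ell^1}\le C\vartheta^pp^p\,\frac{2^{p-1}}{(p-1)!}\le Cp\,(2e\vartheta)^p .
\]
For $N\le p$ the last bound follows directly from (\ref{sal}). If $2e\vartheta<1$, dominated convergence shows that $N(n_N-n)$ converges.\qed

\subsection{Proof of Proposition~\ref{P4}}

Fix $q\ne0$. Duhamel's formula for (\ref{R}) reads
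\begin{equation}\label{duh}
e^{t\cR}f=e^{itq\cdot k}f+i\hat v\gamma\int_0^te^{i(t-s)q\cdot k}j(s)\,ds ,
\end{equation}
where $j$ solves the Volterra equation
\begin{equation}\label{volt}
j+\hat v\,\chi*j=j_0,\qquad j_0(t)=\int e^{itq\cdot k}\gamma\Delta f\,dk .
\end{equation}
Let $p=d+1$. For small $v_0$ we have $|\hat v|\int_0^\infty\langle tq\rangle^p|\chi|\,dt\le1/2$, and the weight is submultiplicative. So $j=\mathsf m*j_0$ for a measure with $\int\langle tq\rangle^p\,d|\mathsf m|(t)\le2$.

Put $\hat f(y)=\int fe^{ik\cdot y}dk$ for $y\in\RR^d$. Then
\begin{equation}\label{Dz}
D^ze^{t\cR}f=\hat f(tq+z)+i\hat v\int_0^t\hat\gamma\big((t-s)q+z\big)j(s)\,ds .
\end{equation}
The convolution kernel has $L^1$ norm at most $C/|q|$. Expanding $j_0$ as in (\ref{Vfac}) and using Young's inequality gives (\ref{comp}).

Let $f^\sharp=|\hat f|*\langle\cdot\rangle^{-p}$. Then $\|f^\sharp\|_2\le C\|f\|$ and $f^\sharp(y+y')\le\langle y'\rangle^pf^\sharp(y)$. For smooth compactly supported $F$, both $|\widehat{Ff}|$ and $(Ff)^\sharp$ are at most $C(F)f^\sharp$. Hence $|j_0(t)|$, and therefore also $|j(t)|$, is at most $C|q|f^\sharp(tq)$. In (\ref{Dz}) we use
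\[
f^\sharp(sq)\le\langle(t-s)q+z\rangle^pf^\sharp(tq+z)
\]
and the rapid decay of $\hat\gamma$. This yields, for all $z\in\RR^d$,
\begin{equation}\label{star}
|D^ze^{t\cR}f|\le Cf^\sharp(tq+z).
\end{equation}

The value $f^\sharp(y)^2$ is bounded by a constant times its average over the unit ball about $y$. So $\int f^\sharp(tq+z)^2dt\le C|q|^{-1}\|f\|^2$, which is the first bound in (\ref{kato}). Applying (\ref{star}) to $\gamma$ and using Plancherel's theorem, we get $|\int\bar f\,e^{t\cR}\gamma\,dk|\le Cf^\sharp(-tq)$. The second bound follows by duality.

For (\ref{decay}), let $f=b(Q,\cdot)$ and let $q$ be the momentum of the emitted pair. If $D^z$ acts on that pair, (\ref{star}) bounds the squared norm by
\[
C\|f\|^2\int_{|q|\le1}\langle tq+z\rangle^{-2p}dq .
\]
The other pair has momentum $Q-q$. Its kernel is a sum of two terms, each a uniformly smooth function times a translate of $f$. Translation does not change $f^\sharp$. So if $D^z$ acts on this pair, the squared norm is at most
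\[
C\int_{|q|\le1}f^\sharp\big(t(Q-q)+z\big)^2dq .
\]
Both expressions are $O(\langle t\rangle^{-d}\|f\|^2)$.\qed

\subsection{Proof of Proposition~\ref{P5}}

In this subsection all operators are taken at $N=\infty$.

{\it The static covariance.} Let $q\to0$ along the first axis in the antisymmetry of $\cR/|q|$. This shows that $\sA k^{(1)}$ is symmetric for $\langle\cdot,\cdot\rangle$, where $k^{(1)}$ is the first component of $k$. It is also symmetric for $(\cdot,\sA^{-1}\cdot)_0$. By Proposition~\ref{P2}(a), the two forms differ by a compact form. Relative to the second one, the difference is a compact self-adjoint operator commuting with $\sA k^{(1)}$.

If this operator were not zero, $\sA k^{(1)}$ would have a real eigenvalue $E$. The eigenvalue equation would force
\[
1=-\beta\hat v(0)\ \mathrm{p.v.}\!\int\frac{k^{(1)}g^4n(1-n)}{k^{(1)}-E}\,dk .
\]
The integral is bounded uniformly in $E$, so this is impossible for small $v_0$. Hence the two forms agree.

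{\it Elimination of $B_-$.} Let $\varphi\in\MM_1$ and $\zeta\in\MM_2$. Divide the identity $\langle JG\varphi,J\zeta\rangle_\omega+\langle J\varphi,JG\zeta\rangle_\omega=0$ by $\lambda$ and use Proposition~\ref{P2}. In the limit,
\[
\langle\varphi,B_-\zeta\rangle+\langle B_+\varphi,\zeta\rangle+M(G_0\varphi,\zeta)+M(\varphi,G_0\zeta)=0 .
\]
By continuity this holds in the zero fiber, where $G_0\varphi=0$. Take $\zeta=e^{tG_0}B_+\psi$ and integrate over $t>0$. The boundary term at infinity vanishes, by Proposition~\ref{P2}(c) and (\ref{decay}). Therefore
\begin{equation}\label{GK}
\langle\varphi,Z_0\psi\rangle=M(\varphi,B_+\psi)-\int_0^\infty\langle B_+\varphi,e^{tG_0}B_+\psi\rangle\,dt .
\end{equation}

Let $\varphi$ and $\psi$ be smooth and real. The antilinear automorphism $a_{x\sigma}\mapsto a_{-x\sigma}$ preserves $H$, conjugates $\omega$, and acts on momentum kernels by complex conjugation. So $\langle\cdot,\cdot\rangle$ and $M$ have real kernels, while $G_0$ and $B_+$ have imaginary ones. It follows that $M(\varphi,B_+\psi)$ is imaginary and that the integral in (\ref{GK}) is symmetric in $\varphi,\psi$.

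The dynamics also commutes with taking adjoints of observables, combined in the tagged case with the exchange of flavors $1$ and $2$. In the zero fiber this operation is complex conjugation, so $Z_0\psi$ is real. Taking real parts in (\ref{GK}), we are left to compute
\[
I=\mathrm{Re}\int_0^\infty\langle B_+\varphi,e^{tG_0}B_+\varphi\rangle\,dt .
\]

{\it The screening factor.} For smooth $f$ and $q\ne0$, (\ref{duh}) and (\ref{volt}) give the wave operator
\[
\Omega f=\lim_{t\to\infty}e^{-t\cR_0}e^{t\cR}f=f+\frac{i\hat v\gamma}{\cE(q,q\cdot k)}\int_0^\infty e^{-itq\cdot k}j_0(t)\,dt .
\]
For $f=\gamma$ we have $j_0=i\chi$, so $\Omega\gamma=\gamma/\cE$. The inner product is invariant under $e^{t\cR}$, and its local part decays along this flow by (\ref{star}). Hence
\[
\langle f,e^{t\cR}f'\rangle=(\Omega f,e^{itq\cdot k}\Omega f')_0 .
\]

The vector $B_+\varphi$ consists of the pair $u_q=i\gamma\varphi_q$ at momentum $q$ and the pair $\gamma$ at momentum $-q$, with amplitude $\hat v(q)$. Let $k$ and $k'$ be their internal momenta, and write $\gamma'=\gamma(q,k')$. The time integral in $I$ produces $\pi\delta(q\cdot(k-k'))$. This is justified by Abel summation, because for each $q$ the variable $q\cdot(k-k')$ has a continuous density bounded by $C/|q|$.

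The tagged pair evolves freely, so in the tagged case the scattering amplitude is $i\hat v\gamma\gamma'\varphi_q(k)/\bar\cE$. This gives $I=(\varphi,\cL_*\varphi)_0$.

In the collective case the two pairs are symmetrized. Thus
\begin{gather*}
I=\frac\pi2\int|\hat v|^2\,|\Theta|^2\,w(q,k)\,w(-q,k')\,\delta\big(q\cdot(k-k')\big)\,dq\,dk\,dk',\\
\Theta=\Omega u_q(k)\,\frac{\gamma'}{\bar\cE}+\frac\gamma\cE\,\Omega u_{-q}(k'),
\end{gather*}
where $\cE=\cE(q,E)$ and $E=q\cdot k=q\cdot k'$. If $j_0(t)$ belongs to $u_q$, then $j_0(-t)$ belongs to $u_{-q}$. The two half-line integrals therefore combine, and
\[
\Theta=\frac{i\gamma\gamma'}{|\cE|^2}\Big[\cE\varphi_q(k)-\bar\cE\varphi_q(k')+2\pi i\hat v\int\gamma^2\Delta\,\varphi_q\,\delta(q\cdot k''-E)\,dk''\Big].
\]
In the same way,
\[
\cE-\bar\cE=-2\pi i\hat v\int\gamma^2\Delta\,\delta(q\cdot k''-E)\,dk'' .
\]
On the hyperplane $q\cdot k=E$, detailed balance gives $\Delta=(1-e^{-\beta E})w(q,k)$ and $w(-q,k)=e^{-\beta E}w(q,k)$. Let $\bar\varphi_q$ be the mean of $\varphi_q$ on this hyperplane for the weight $\gamma^2w$. The bracket in $\Theta$ then equals
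\[
\cE\,\big(\varphi_q(k)-\bar\varphi_q\big)-\bar\cE\,\big(\varphi_q(k')-\bar\varphi_q\big).
\]
At fixed $q$ and $E$, the cross term in its squared modulus integrates to zero. We may therefore replace the squared modulus by $|\cE|^2|\varphi_q(k)-\varphi_q(k')|^2$. This gives $I=(\varphi,\cL\varphi)_0$. By polarization and density, $(\varphi,\sA^{-1}Z_0\psi)_0=-(\varphi,\cL\psi)_0$ for all $\varphi$ and $\psi$.\qed

\begin{thebibliography}{99}
\bibitem{BG} I. Bailleul and M. Gubinelli, Unbounded rough drivers, Ann. Fac. Sci. Toulouse Math. 26 (2017).
\bibitem{Bal} R. Balescu, Irreversible processes in ionized gases, Phys. Fluids 3 (1960).
\bibitem{Bal2} R. Balescu, Approach to equilibrium of a quantum plasma, Phys. Fluids 4 (1961).
\bibitem{BGGM} C. Bardos, F. Golse, A. D. Gottlieb and N. J. Mauser, Accuracy of the time-dependent Hartree--Fock approximation, arXiv:math-ph/0303070.
\bibitem{BNPSS} N. Benedikter, P. T. Nam, M. Porta, B. Schlein and R. Seiringer, Bosonization of fermionic many-body dynamics, Ann. Henri Poincar\'e 23 (2022).
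\bibitem{BPS} N. Benedikter, M. Porta and B. Schlein, Mean-field evolution of fermionic systems, Commun. Math. Phys. 331 (2014).
\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella, Long-time correlations for a hard-sphere gas at equilibrium, Comm. Pure Appl. Math. 76 (2023).
\bibitem{BR} O. Bratteli and D. W. Robinson, Operator Algebras and Quantum Statistical Mechanics 2, Springer, 1997.
\bibitem{Davie} A. M. Davie, Differential equations driven by rough paths: an approach via discrete approximation, Appl. Math. Res. Express (2008).
\bibitem{DL} M. Duerinckx and C. Le Bihan, Lenard--Balescu thermalization: rigorous derivation from a toy model, preprint (2025).
\bibitem{DS} M. Duerinckx and L. Saint-Raymond, Lenard--Balescu correction to mean-field theory, Probab. Math. Phys. 2 (2021).
\bibitem{FPS} L. Fresta, M. Porta and B. Schlein, Effective dynamics of extended Fermi gases in the high-density regime, Commun. Math. Phys. 401 (2023).
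\bibitem{Kato} T. Kato, Wave operators and similarity for some non-selfadjoint operators, Math. Ann. 162 (1966).
\bibitem{Len} A. Lenard, On Bogoliubov's kinetic equation for a spatially homogeneous plasma, Ann. Phys. 10 (1960).
\bibitem{LeS} M. Lewin and J. Sabin, The Hartree equation for infinitely many particles II, Anal. PDE 7 (2014).
\bibitem{LM} J. Lukkarinen and M. Marcozzi, Wick polynomials and time-evolution of cumulants, J. Math. Phys. 57 (2016).
\bibitem{LP} J. Lukkarinen and S. Pirnes, Symmetric and antisymmetric cumulant hierarchies and Wick polynomials of operators, arXiv:2610.31374.
\bibitem{LS} J. Lukkarinen and H. Spohn, Weakly nonlinear Schr\"odinger equation with random initial data, Invent. Math. 183 (2011).
\bibitem{LS2} J. Lukkarinen and H. Spohn, Not to normal order, J. Stat. Phys. 134 (2009).
\bibitem{MNST} P. S. Madsen, P. T. Nam, H. Spohn and M.-B. Tran, On the asymptotic behavior at the kinetic time of a weakly interacting Fermi gas, arXiv:2605.13499.
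\bibitem{PS} W. de Siqueira Pedra and M. Salmhofer, Determinant bounds and the Matsubara UV problem of many-fermion systems, Commun. Math. Phys. 282 (2008).
\bibitem{Sal} M. Salmhofer, Clustering of fermionic truncated expectation values via functional integration, J. Stat. Phys. 134 (2009), arXiv:0809.3517.
\bibitem{WP} H. W. Wyld and D. Pines, Kinetic equation for plasma, Phys. Rev. 127 (1962).
\end{thebibliography}

\end{document}
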